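\documentclass[12pt]{amsart}
\usepackage{amsmath,amsfonts,amssymb,amsthm}

\newcommand{\R}{\mathbb R}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}
\newcommand{\cW}{\mathcal W}
\newcommand{\eps}{\varepsilon}
\newcommand{\vhi}{\varphi}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\sys}{sys}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\begin{document}
\title{Critical Exponents for Unique Ergodicity of Translation Flows}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass{32G15, 30F30, 30F60, 37A25}
\keywords{Abelian differentials, Teichm\"uller geodesics, systole,
unique ergodicity, slow divergence}
\begin{abstract}
The vertical foliation of a translation surface is known to be uniquely
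ergodic if the systole along its Teichm\"uller geodesic is at least
$t^{-1/2-o(1)}$. In every stratum we replace $1/2$ by an explicit larger
exponent. In genus two our exponents, $1$ for $\cH(2)$ and $3/4$ for
$\cH(1,1)$, are optimal, which answers a question of Chaika and Trevi\~no.
In genus $g$ we show that the optimal exponent is $1/2+e^{-\Theta(g)}$.
\end{abstract}
\maketitle

\section{Introduction}
Throughout, $(X,\omega)$ is a translation surface of area one and genus
$g\ge2$, with set of zeroes $\Sigma$ and vertical foliation $\cF_v$. We put
$$\nu=\dim H_1(X,\Sigma;\R)=2g-1+|\Sigma|.$$
We ask how slowly the flat metric can degenerate under the Teichm\"uller
flow when $\cF_v$ is not uniquely ergodic.

\textbf{Rates of divergence.}
Write $\omega=dx+i\,dy$ and let $X_t$ be the same surface equipped with the
form $e^{t/2}dx+ie^{-t/2}dy$. The least length of a saddle connection in
$X_t$ is denoted by $\ell(X_t)$, and the least length of an essential
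closed curve by $\sys(X_t)$. Thus $\ell(X_t)\le\sys(X_t)$. Set
$d(t)=-2\log\ell(X_t)$. Cheung and Eskin \cite{CE,CE2} proved that for a
small $\eps>0$, depending on the stratum, the condition
\begin{equation}\label{eq:CE}
  d(t)\le\eps\log t+C\qquad\text{for all }t\ge1
\end{equation}
forces $\cF_v$ to be uniquely ergodic. Define
$$\eps_*=\frac{\kappa}{\kappa-1},\qquad\text{where}\quad
\kappa=\begin{cases}3&\text{in the stratum }\cH(1,1),\\
2^{\nu-3}&\text{in every other stratum.}\end{cases}$$
So $\eps_*=2$ in $\cH(2)$, $\eps_*=3/2$ in $\cH(1,1)$, and always
$\eps_*>1$.

\begin{theorem}\label{thm:main}
If $\sys(X_t)\ge c\,t^{-\eps_*/2}$ for some $c>0$ and all $t\ge1$, then
$\cF_v$ is uniquely ergodic. In particular, this is so if \eqref{eq:CE}
holds with $\eps=\eps_*$.
\end{theorem}

Results of this kind are quantitative forms of Masur's criterion \cite{Ma}.
The exponent indicated in \cite{CE} is $1/(2\nu)$. Trevi\~no \cite{Tr}
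showed that $\int_0^\infty\sys(X_t)^2\,dt=\infty$ implies unique
ergodicity, which gives $\eps=1$. The strongest logarithmic law we know of
is that of Chaika and Trevi\~no \cite{CT}, who proved unique ergodicity
when
$$\alpha:=\limsup_{t\to\infty}\frac{-\log\sys(X_t)}{\log t}$$
equals $1/2$. This corresponds to $\eps=1+o(1)$. (Their argument appears to
leave some room, but they state no larger exponent.) They also gave an
example with $\alpha=1$ that is not uniquely ergodic, and asked whether
there is one with $\alpha<1$.

In genus two Theorem~\ref{thm:main} cannot be improved, even by a multiple
of $\log\log t$.

\begin{theorem}\label{thm:two}
For every $\theta>0$, each of $\cH(2)$ and $\cH(1,1)$ contains a surface
with minimal nonergodic $\cF_v$ such that, for all large $t$,
$$d(t)\le\eps_*\log t+\theta\log\log t+C.$$
\end{theorem}

The example in $\cH(1,1)$ has $\alpha=3/4$. The answer to the question in
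\cite{CT} is therefore yes, and $3/4$ is the least value possible in genus
two.

Let $\eps_g$ be the supremum of those $\eps$ for which \eqref{eq:CE}
implies unique ergodicity on all surfaces of genus $g$. The two theorems
give $\eps_2=3/2$. We do not find $\eps_g$ exactly for $g\ge3$, but the
exponential dependence on the genus in Theorem~\ref{thm:main} turns out to
be necessary.

\begin{theorem}\label{thm:high}
Let $g\ge9$ and $L=\lfloor(g-1)/4\rfloor$. Then
$$2^{-(4g-6)}<\eps_g-1\le(L+2)\,2^{-L}.$$
In particular, $\eps=1$ is the largest exponent valid in all genera.
\end{theorem}

\emph{Outline.}
In \S\ref{S:Delaunay} we define the scale at which short saddle connections
cut the surface into pieces of definite area. In \S\ref{S:Separation} we
show that this scale is square summable along a nonergodic geodesic. In
\S\ref{S:Gaps} we show that it regularly exceeds a multiple of
$\delta^{1-1/\kappa}$ as long as the systole stays above $\delta$, and we
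deduce Theorem~\ref{thm:main}. The examples are built in
\S\ref{S:Staircases} and \S\ref{S:Examples}, independently of the earlier
sections.

\section{Delaunay Graphs}\label{S:Delaunay}
We write $|\gamma|_t$ for length in $X_t$, and $h(\gamma)$, $v(\gamma)$ for
the absolute values of the horizontal and vertical components in $X$ of a
saddle connection $\gamma$. The flat metric is nonpositively curved. Hence
every essential closed curve is homotopic to a concatenation of saddle
connections that is a shortest representative in all $X_t$ at once. For any
concatenation $\gamma$ of saddle connections and any $T\ge0$,
\begin{equation}\label{eq:V}
  |\gamma|_{t\pm T}\le e^{T/2}|\gamma|_t,\qquad
  |\gamma|_t\le e^{-T/2}\bigl(|\gamma|_{t-T}+|\gamma|_{t+T}\bigr).
\end{equation}

We recall the Delaunay decomposition from \cite[\S4]{MS}. Let $r(z)$ be the
distance from $z$ to $\Sigma$. In the universal cover, the open ball of
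radius $r(z)$ about $z$ is a Euclidean disk, and the zeroes nearest to $z$
span a vertex, an edge or an inscribed convex polygon. These cells descend
to a decomposition of $X$ with at most $E=3(\nu-1)$ edges. The
circumcenters of the two polygons adjacent to an edge $e$ are joined by a
segment on which
\begin{equation}\label{eq:voronoi}
  r^2=|e|^2/4+u^2
\end{equation}
for a suitable arclength parameter $u$.

Let $G(\rho)$ be the union of $\Sigma$ and the Delaunay edges of length at
most $\rho$. Let $V(\rho)\subset H_1(X,\Sigma;\R)$ be spanned by the paths
of length at most $\rho$ with endpoints in $\Sigma$. For $X_t$ we write
$G_t(\rho)$ and $V_t(\rho)$.

\begin{lemma}\label{lem:basic}
\textup{(a)} A path of length at most $\rho$ with endpoints in $\Sigma$ is
homotopic, with fixed endpoints, to a path in $G(\rho)$. In particular, the
edges of $G(\rho)$ span $V(\rho)$.

\textup{(b)} There is $K_0\ge1$, depending only on the stratum, with the
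following property. If $\gamma,\gamma_1,\dots,\gamma_k$ are saddle
connections, no two of which cross, and $[\gamma]$ lies in the span of the
$[\gamma_i]$, then $[\gamma]=\sum a_i[\gamma_i]$ with $\sum|a_i|\le K_0$.
\end{lemma}
\begin{proof}
(a) Lift the path to the universal cover. Each of its points $z$ has
$r(z)\le\rho/2$, so the zeroes nearest to $z$ lie in a single component of
the preimage of $G(\rho)$. For $z'$ close to $z$, the zeroes nearest to
$z'$ are among those nearest to $z$. The component is therefore constant
along the path, and it contains both endpoints.

(b) The saddle connections are edges of a triangulation with vertex set
$\Sigma$. The linear relations among the classes of its edges depend only
on its combinatorial type, and there are finitely many types.
\end{proof}

The next quantity is a variant, taking area into account, of the length of
the shortest separating system of \cite{CE2}.

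\begin{definition}
For $0<\eta\le1/2$, the \emph{separation scale} $s_\eta(X)$ is the least
$\rho$ such that every component of $X\setminus G(\rho)$ has area at most
$1-\eta$. It is $\infty$ if there is no such $\rho$.
\end{definition}

By a \emph{boundary curve} of $G(\rho)$ we mean a boundary component of a
thin regular neighborhood of it. Such a curve is homotopic to a loop of
length at most $2E\rho$. Put $r_0=\sqrt\eta/(4E)$.

\begin{lemma}\label{lem:separate}
If $s_\eta(X)\le\rho\le r_0$, then
\begin{enumerate}
\item[(a)] at least two components of $X\setminus G(\rho)$ are not disks,
and $\dim V(\rho)\le\nu-2$;
\item[(b)] $G(\rho)$ has an essential boundary curve, so that
$\sys(X)\le2E\rho$ and $\dim V(\rho)\ge1$.
\end{enumerate}
\end{lemma}
\begin{proof}
Integrating $x\,dy$ shows that a disk of perimeter $l$ has area at most
$l^2$. So a family of disks of total perimeter at most $3E\rho$ has total
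area less than $\eta$.

(a) It follows that the components other than disks have total area greater
than $1-\eta$, so there are at least two. By the exact sequence of the
triple $(X,G(\rho),\Sigma)$ and duality, the codimension of $V(\rho)$ is
$\dim H_1(X,G(\rho))=\dim H^1(X\setminus G(\rho))\ge2$.

(b) Take a regular neighborhood $U$ of area less than $1/2$ and perimeter
at most $3E\rho$. Suppose all its boundary curves bound disks. These disks
are nested or disjoint, so the complement of their union is connected. It
misses $\partial U$ and has area greater than $1-\eta$. But then it fits
neither in $U$ nor in a component of $X\setminus G(\rho)$, a contradiction.
For the last assertion, an edge has nonzero holonomy and so a nonzero
class.
\end{proof}

\begin{lemma}\label{lem:boundary}
Let $\cC$ be the set of free homotopy classes of loops in $G(\rho)$. An
essential simple closed curve $\sigma$ is homotopic to a boundary curve of
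$G(\rho)$ if and only if $\sigma\in\cC$ and $\sigma$ has geometric
intersection number zero with every element of $\cC$.
\end{lemma}
\begin{proof}
Necessity is clear. Conversely, take a component of the regular
neighborhood that carries $\sigma$, and cap off its inessential boundary
curves by the disks they bound. The result $S$ is a $\pi_1$-injective
subsurface, all of whose loops belong to $\cC$. An essential curve in $S$
that is not peripheral has positive intersection number with some closed
curve in $S$. Thus $\sigma$ is peripheral, and being simple it is homotopic
to a component of $\partial S$.
\end{proof}

\section{Separation}\label{S:Separation}
We attach to an invariant function a family of holomorphic functions whose
imaginary parts are square summable in time. This device comes from Forni
\cite{Fo} and Trevi\~no \cite{Tr}. What we need in addition is that the
imaginary parts control the separation scale, and not only the systole.

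\begin{lemma}\label{lem:osc}
Let $F$ be holomorphic on $X\setminus\Sigma$ and let
$\beta=\|\Im F\|_{L^2(X)}$. If $z,z'$ lie in the same component of
$X\setminus G(\rho)$ and $r(z),r(z')\ge\rho$, then
$|F(z)-F(z')|\le C_0\beta/\rho$, where $C_0$ depends only on the stratum.
\end{lemma}
\begin{proof}
We first show that, in natural coordinates,
\begin{equation}\label{eq:grad}
  |F'(z)|\le C\beta/r(z)^2
\end{equation}
with $C$ absolute. Put $r=r(z)$. If the disk of radius $r/10$ about $z$ is
embedded, this is the interior gradient estimate for the harmonic function
$\Im F$. Otherwise $z$ lies on a closed regular geodesic of length
$c\le r/5$. The maximal cylinder containing it extends at least
$r-c/2\ge r/2$ to each side. Points within $r/4$ of the geodesic are
centers of embedded disks of radius $c/2$, so $|F'|\le C\beta/c^2$ there.
Rotate the coordinate $\zeta$ so that the geodesic is the real axis. The
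Laurent series of $F'$ in $e^{2\pi i\zeta/c}$ has no constant term, and
Cauchy's estimates give
$$|F'(z)|\le 2C\beta c^{-2}\sum_{k\ge1}e^{-\pi kr/(2c)}\le C'\beta/r^2.$$
This proves \eqref{eq:grad}.

Join a point $z$ of a closed Delaunay polygon to the circumcenter by a
segment in the circumscribed disk. At distance $u$ from $z$ along this
segment, $r\ge\max(u,r(z)-u)\ge(u+r(z))/3$. By \eqref{eq:grad}, $F$ varies
by $O(\beta/r(z))$ along it. By \eqref{eq:voronoi} and \eqref{eq:grad}, the
values of $F$ at the circumcenters of the polygons adjacent to an edge $e$
differ by $O(\beta/|e|)$. Finally, any two polygons in a component of
$X\setminus G(\rho)$ are connected by a chain that crosses at most $E$
edges, each longer than $\rho$.
\end{proof}

\begin{proposition}\label{prop:sum}
Suppose $\cF_v$ is minimal and area is not ergodic for the vertical flow.
Then there are $\eta$ and $t_*$ such that $\sum_j s_\eta(X_{t_j})^2<\infty$
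whenever $t_1\ge t_*$ and $t_{j+1}\ge t_j+1$ for all $j$.
\end{proposition}
\begin{proof}
Let $f\ne0$ be a bounded real invariant function of mean zero. Let $\cE$ be
the closure in $L^2(X)\times L^2(X)$ of the gradients
$(\partial_x\vhi,\partial_y\vhi)$ of real Lipschitz functions. Let
$(p_t,q_t)$ be the element of $(f,0)+\cE$ that minimizes
$$\|(p,q)\|_t^2=\int_X\bigl(p^2+e^{2t}q^2\bigr),$$
and let $\Phi(t)\le\|f\|^2$ be the minimum. Note that $\int p_t=0$. Also
$\Phi(0)>0$. Otherwise $(f,0)$ would be the gradient of a function,
necessarily Lipschitz and constant on vertical leaves, and minimality would
give $f=0$.

On $X\setminus\Sigma$ we have $\partial_yp_t=\partial_xq_t$ in the weak
sense, because $\partial_yf=0$. The minimizing property gives
$\partial_xp_t+e^{2t}\partial_yq_t=0$. These are the Cauchy--Riemann
equations on $X_t$ for $F_t=p_t-ie^tq_t$, which is therefore holomorphic on
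$X_t\setminus\Sigma$. Put $\beta(t)=\|\Im F_t\|$.

Since $(p_t,q_t)$ is orthogonal to $\cE$ for the norm $\|\cdot\|_t$, we
have for $t'>t$
\begin{align*}
  \|p_{t'}-p_t\|^2&\le\|(p_{t'},q_{t'})\|_t^2-\Phi(t)\\
  &=\Phi(t')-\Phi(t)-\bigl(1-e^{-2(t'-t)}\bigr)\beta(t')^2.
\end{align*}
Hence $\Phi$ is nondecreasing, $p_t$ converges in $L^2$ to some $p$, and
\begin{equation}\label{eq:beta}
  \beta(t)^2\le2\bigl(\Phi(t)-\Phi(t-1)\bigr).
\end{equation}
In particular $\beta(t)\to0$, and $\|p\|^2=\lim\Phi(t)>0$. As $p$ has mean
zero, it is not constant. For the same reason $F_t$ is not constant for
$t\ge0$, so $\beta(t)>0$.

Choose $a\in\R$ and $\lambda,\eta>0$ such that $\{p<a-2\lambda\}$ and
$\{p>a+2\lambda\}$ both have area at least $2\eta$. Let
$\rho=C_0\beta(t)/\lambda$. The $\rho$-neighborhood of $\Sigma$ in $X_t$
has area $O(\rho^2)$, which tends to zero. So for large $t$ the parts of
$\{p_t<a-\lambda\}$ and $\{p_t>a+\lambda\}$ outside this neighborhood both
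have area at least $\eta$. By Lemma~\ref{lem:osc}, no component of
$X\setminus G_t(\rho)$ meets both parts. Thus
$s_\eta(X_t)\le C_0\beta(t)/\lambda$. Now sum \eqref{eq:beta} over the
$t_j$.
\end{proof}

\section{Gaps}\label{S:Gaps}
That the systole cannot stay for long in a narrow range of small values was
shown in \cite{CT}, using the complexes of \cite{KMS}. We pursue this idea
by following the dimension of $V_t(\rho)$ as $\rho$ grows. Fix $\eta$ and
put $K=4EK_0$. The first lemma says that a lasting gap between the jumps of
this dimension produces a very short curve.

\begin{lemma}\label{lem:gap}
Let $K\rho\le r_0$. If $s_\eta(X_t)\le\rho$ and $V_t(\rho)=V_t(K\rho)$ for
all $t\in[t_0-T,t_0+T]$, then $\sys(X_{t_0})\le K\rho\,e^{-T/2}$.
\end{lemma}
\begin{proof}
For $t$ in the interval write $G_t=G_t(K\rho)$. The class of an edge of
$G_t$ lies in $V_t(\rho)$. The length of a saddle connection is the modulus
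of its holonomy, so by Lemma~\ref{lem:basic} the edge has length at most
$K_0\rho$ in $X_t$. If $|t-t'|\le1$, its length in $X_{t'}$ is less than
$K\rho$, and it is homotopic with fixed endpoints into $G_{t'}$. It follows
that the set of free homotopy classes of loops in $G_t$ does not depend on
$t$.

By Lemma~\ref{lem:separate}, $G_{t_0}$ has an essential boundary curve. By
Lemma~\ref{lem:boundary}, this curve is homotopic to a boundary curve of
each of $G_{t_0\pm T}$. Its geodesic representative thus has length at most
$2EK_0\rho$ at the times $t_0\pm T$. Apply \eqref{eq:V}.
\end{proof}

The optimal exponent in $\cH(1,1)$ needs one more lemma.

\begin{lemma}\label{lem:slits}
Let $X\in\cH(1,1)$, $0<\delta\le Ks$, $s\le r_0$ and $T=4\log(Ks/\delta)$.
If $\sys(X_t)\ge\delta$ and $s_\eta(X_t)\le s$ for all
$t\in[t_0-T,t_0+T]$, then $\dim V_{t_0}(3K^2s^3/\delta^2)\ge3$.
\end{lemma}
\begin{proof}
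The hyperelliptic involution $\iota$ has derivative $-1$ and exchanges the
two zeroes. Call a saddle connection $w$ a \emph{slit} if $\iota w\ne w$. A
slit projects to a simple closed curve in the sphere $X/\iota$. Hence
$Z=w\cup\iota w$ contains $\Sigma$ and divides $X$ into two open sets
$X^\pm$, one on each side of $w$. Since $Z$ contains an essential closed
curve, $\sys(X_t)\le2|w|_t$.

At each time $t$ of the interval there is a slit of length at most $s$.
Otherwise every edge of $G_t(s)$ is $\iota$-invariant, and $G_t(s)$ is the
preimage of a tree in the sphere. Its complement is then connected or a
pair of disks, contrary to Lemma~\ref{lem:separate}(a).

Let $\cW$ be the finite set of slits that have length at most $s$ at some
time of the interval. Put $\rho=3se^{T/2}=3K^2s^3/\delta^2$, so that
$|w|_{t_0}\le\rho/3$ for $w\in\cW$. Suppose that $\dim V_{t_0}(\rho)\le2$.

We claim that no two slits $w,w'\in\cW$ cross. If they did, the two arcs of
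$w'\setminus Z$ adjacent to a crossing would lie in $X^+$ and $X^-$.
Prolong them along $Z$ to paths $\gamma^\pm$ with endpoints in $\Sigma$ and
$|\gamma^\pm|_{t_0}\le\rho$. The holonomies of $\gamma^\pm$ are not real
multiples of that of $w$. So their images in
$$H_1(X,Z)=H_1(X^+\cup Z,Z)\oplus H_1(X^-\cup Z,Z)$$
are nonzero, and they lie in different summands. Thus $[w]$, $[\gamma^+]$,
$[\gamma^-]$ are independent elements of $V_{t_0}(\rho)$. This proves the
claim.

Let $w_1$ minimize $h$ and $w_2$ minimize $v$ on $\cW$, and let $w\in\cW$.
If $[w_1]$ is a multiple of $[w]$, Lemma~\ref{lem:basic}(b) gives
$|w_1|_t\le K_0|w|_t$ for all $t$. If not, $[w_2]$ lies in the span of
$[w_1]$ and $[w]$, and the same lemma gives $h(w_2)\le K_0h(w)$. Since
$v(w_2)\le v(w)$, we get $|w_2|_t\le K_0|w|_t$ for all $t$.

So $[t_0-T,t_0+T]$ is covered by the two sets $\{t:|w_i|_t\le K_0s\}$,
which are intervals. One of them contains a subinterval of length $T$ of
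$[t_0-T,t_0+T]$. At its midpoint, \eqref{eq:V} shows that the systole is at
most $4K_0se^{-T/4}=\delta/E$. This is a contradiction.
\end{proof}

\begin{proposition}\label{prop:window}
There is $c_1>0$, depending only on $\eta$ and the stratum, with the
following property. If $0<\delta<1$ and $\sys(X_t)\ge\delta$ on a closed
interval $J$ of length at least $4\nu\log(1/\delta)$, then
$s_\eta(X_t)>c_1\delta^{1-1/\kappa}$ for some $t\in J$.
\end{proposition}
\begin{proof}
Suppose that $s_\eta(X_t)\le s:=c_1\delta^{1-1/\kappa}$ on $J$, where
$c_1\le r_0$. By Lemma~\ref{lem:separate}(b), $\delta\le2Es\le Ks$. Put
$$\rho_1=s,\qquad\rho_{k+1}=2K^2\rho_k^2/\delta\qquad(1\le k<\nu-2),$$
so that $2K^2\rho_k/\delta=(2K^2s/\delta)^{2^{k-1}}$. In $\cH(1,1)$, where
$\nu-2=3$, replace the last term by $\rho_3=3K^2s^3/\delta^2$. In all cases
the sequence is increasing and $\rho_{\nu-2}\le(2K^2c_1)^\kappa$. Choose
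$c_1$ so small that $2K(2K^2c_1)^\kappa\le r_0$.

Let $J_k$ be obtained from $J$ by removing a segment of length
$2k\log(1/\delta)$ at each end. Define $T_k$ by
$e^{T_k/2}=2K\rho_k/\delta$, and note that $0\le T_k\le2\log(1/\delta)$.
We claim that
\begin{equation}\label{eq:rank}
  \dim V_t(\rho_k)\ge k\qquad\text{for }t\in J_k,\quad1\le k\le\nu-2.
\end{equation}
For $k=1$ this is Lemma~\ref{lem:separate}(b), and for $k=3$ in $\cH(1,1)$
it is Lemma~\ref{lem:slits}. In the other cases, suppose that it holds for
$k$ and that $\dim V_{t_0}(\rho_{k+1})\le k$ for some $t_0\in J_{k+1}$. If
$|t-t_0|\le T_k$, then $t\in J_k$ and
$$V_t(\rho_k)\subset V_t(K\rho_k)\subset V_{t_0}(e^{T_k/2}K\rho_k)
  =V_{t_0}(\rho_{k+1}).$$
Comparing dimensions, we see that these spaces coincide.
Lemma~\ref{lem:gap} gives $\sys(X_{t_0})\le\delta/2$, which is false. This
proves \eqref{eq:rank}.

Now take $k=\nu-2$. By \eqref{eq:rank} and Lemma~\ref{lem:separate}(a),
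$V_t(\rho_k)=V_t(K\rho_k)$ for all $t\in J_k$. Lemma~\ref{lem:gap} with
$T=T_k$ gives $\sys(X_{t_0})\le\delta/2$ at the midpoint $t_0$ of $J$, a
contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
A closed vertical leaf or a cycle of vertical saddle connections would make
the systole decay exponentially. So there is none, and $\cF_v$ is minimal
(see \cite{MT}).

Suppose $\cF_v$ is not uniquely ergodic. We reduce to the case where area
is not ergodic, a step credited to Chaika in \cite{Tr}. Let $\xi$ be the
transverse measure of an invariant probability measure other than area. It
has no atoms. Replacing $dx$ by $(dx+\xi)/2$ and keeping $dy$, we obtain a
translation surface $X'$ of area one in the same stratum, with the same
vertical leaves. Its area measure is the average of two distinct invariant
probability measures, so it is not ergodic. The identity $X'_t\to X_t$ is
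$2$-Lipschitz, so $\sys(X'_t)\ge\sys(X_t)/2$. We may therefore replace $X$
by $X'$.

Take $\eta$ from Proposition~\ref{prop:sum}. Let $\tau_j=8\nu j\log j$ and
$\delta_j=c\,\tau_{j+1}^{-\eps_*/2}$. Since $\eps_*\le2$, the interval
$[\tau_j,\tau_{j+1}-1]$ has length at least $4\nu\log(1/\delta_j)$ for
large $j$. As $1-1/\kappa=1/\eps_*$, Proposition~\ref{prop:window} gives a
time $t_j$ in this interval with
$$s_\eta(X_{t_j})^2\ge c_1^2\,\delta_j^{2/\eps_*}
  =c_1^2\,c^{2/\eps_*}/\tau_{j+1}.$$
The sum over $j$ diverges, contrary to Proposition~\ref{prop:sum}.
\end{proof}

\section{Staircases}\label{S:Staircases}
Our examples are obtained by repeated Dehn twists, as in \cite{CM}, and
they are nonergodic by the summable exchange of area of Masur and Smillie
\cite{MS}. The twists are compositions of the staircase moves of Delecroix
and Ulcigrai \cite{DU}, and Lemma~\ref{lem:product} is close to their
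description of best approximations. The main point will be the timing of
the twists.

Fix $n\ge3$. We call $0,\dots,n$ \emph{letters}, and say that two letters
are \emph{neighbors} if they differ by one. Given positive \emph{widths}
$x_i$ and \emph{heights} $y_i$, let $e_i=((-1)^ix_i,y_i)$. For
$1\le i\le n$ let $P_i$ be the parallelogram spanned by $e_{i-1}$ and
$e_i$. Its area is
$$|P_i|=x_{i-1}y_i+x_iy_{i-1}.$$
For $0<i<n$, glue the sides of $P_i$ parallel to $e_i$ to the opposite
sides of $P_{i+1}$, forming an annulus $C_i=P_i\cup P_{i+1}$. Glue the two
sides of $P_1$ parallel to $e_0$ to each other, forming an annulus $C_0$,
and form $C_n$ from $P_n$ in the same way. The resulting \emph{staircase}
lies in $\cH(2g-2)$ if $n=2g-1$ and in $\cH(g-1,g-1)$ if $n=2g$. All
vertices are zeroes. Each corner of a parallelogram contains exactly one
horizontal or vertical ray, so each quadrant at a zero contains exactly one
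side.

Quantities with index $-1$ or $n+1$ are taken to be zero. The annulus $C_i$
develops onto the strip between $\Gamma$ and $\Gamma+e_i$, where $\Gamma$
is a polygonal line with steps alternately $e_{i-1}$ and $e_{i+1}$. Let
$N\ge2$ be an integer and $e_i'=e_i+N(e_{i-1}+e_{i+1})$. Then
$\Gamma+e_i'=\Gamma+e_i$, and the width and height of $e_i'$ satisfy
\begin{equation}\label{eq:twist}
  x_i=x_i'+N(x_{i-1}+x_{i+1}),\qquad y_i'=y_i+N(y_{i-1}+y_{i+1}).
\end{equation}
If $x_i'>0$, we may cut $C_i$ along $e_i'$ instead of $e_i$. This presents
the same surface as a new staircase. We call the operation a \emph{twist of
$i$} of order $N$.

\begin{lemma}\label{lem:product}
Suppose a staircase admits an infinite sequence of twists in which every
letter occurs infinitely often. Let $\gamma$ be a saddle connection. Then
either $h(\gamma)$ is at least the smallest initial width, or one of the
twists satisfies
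$$y_i\le v(\gamma)\quad\text{and}\quad
  h(\gamma)v(\gamma)\ge\tfrac13\min(x_iy_i,\,x_i'y_i').$$
In particular no saddle connection is vertical, and $\cF_v$ is minimal.
\end{lemma}
\begin{proof}
Orient $\gamma$ upward. By symmetry we may assume that it leaves its
initial point, placed at the origin, in a closed first quadrant. The side
in this quadrant carries the same letter $i$ at all stages. At any stage
the line $\Gamma$ through the origin is the graph of a decreasing function,
and the open strip contains no zero. So $\gamma$ enters the strip and
reaches $\Gamma+e_i$ at a point $(x,y)$ with $x\le h(\gamma)$ and
$y\le v(\gamma)$. If $y\le y_i$, then $x\ge x_i$. This gives the first
alternative when $v(\gamma)$ is less than the initial value of $y_i$.

Otherwise, since heights tend to infinity, some twist of $i$ has
$y_i\le v(\gamma)<y_i'$. Consider the point $(x,y)$ at that stage. If
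$y\le y_i$, then $h(\gamma)v(\gamma)\ge x_iy_i$. If not, $(x,y)$ lies on
the monotone arc of $\Gamma+e_i$ from $e_i$ to $e_i'$. This arc passes
through $(1-\lambda)e_i+\lambda e_i'$, where
$\lambda=\lfloor N/2\rfloor/N\in[\frac13,\frac12]$. Before that point we
have $xy\ge x_iy_i/2$, and after it $xy\ge x_i'y_i'/3$.
\end{proof}

\begin{definition}
A \emph{timetable} is a periodic sequence of words $W_m$, each made of
distinct letters, such that every letter occurs in some word. We require
that $0$ and $1$ occur in the same words, with $0$ before $1$, and that $n$
and $n-1$ occur in the same words, with $n$ before $n-1$.
\end{definition}

Fix a timetable and numbers $R,\theta>0$, and put
$$Q_m=\bigl(m(\log m)^{1+\theta}\bigr)^{1/R},\qquad Y_m=Q_3Q_4\cdots Q_m.$$
In \emph{round} $m$ we twist the letters of $W_m$ in order. We start at the
end of a round $m_0$, taken large, with all heights equal to $Y_{m_0}$.
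Constants implied by $\lesssim$ and $\asymp$ depend only on the timetable,
$R$ and $\theta$. For bounded $j$ we have $Q_{m+j}\asymp Q_m$ and
$Y_{m+j}\asymp Q_m^jY_m$.

\emph{Heights.} The order of the $j$th twist in round $m$ is defined to be
the least $N\ge2$ that makes the new height at least $10^jY_m$. We may
assume $Q_{m_0}\ge10^{n+1}$. By induction, all heights are at most
$2\cdot10^{j-1}Y_m$ before this twist, and the new height is at most
$2\cdot10^jY_m$. Thus a twist of $i$ in round $m$ has
\begin{equation}\label{eq:heights}
  y_i'\asymp Y_m,\qquad N\asymp Y_m/(y_{i-1}+y_{i+1}).
\end{equation}

\emph{Widths.} For $M>m_0$, prescribe $x_0y_1=x_ny_{n-1}=1/2$ and
$x_1=\dots=x_{n-1}=0$ at the end of round $M$, and solve \eqref{eq:twist}
backward. We call the result a \emph{truncated solution}. The sum
$\sum|P_i|$ is unchanged by \eqref{eq:twist}, so it equals $1$, and
$x_iy_j\le1$ for neighbors $i,j$ at every stage. We write $x_i(m)$ and
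$y_i(m)$ for the values at the end of round $m$.

\begin{lemma}\label{lem:upper}
Let $0<i<n$ and suppose that a neighbor of $i$ precedes $i$ in $W_m$. Then
the twist of $i$ in round $m$ has order $N\lesssim1$. In a truncated
solution, $x_i\lesssim1/Y_m$ at every stage at which this is the next twist
of $i$.
\end{lemma}
\begin{proof}
The first claim follows from \eqref{eq:heights}. If $m>M$, then $x_i=0$.
Otherwise, just after the twist each of $i-1,i,i+1$ has a neighbor of
height $\asymp Y_m$, and so has width $\lesssim1/Y_m$. Now use
\eqref{eq:twist}.
\end{proof}

\begin{proposition}\label{prop:timetable}
Suppose there is a letter $0<k<n$ such that, for $m_0$ large, all truncated
solutions satisfy the following.
\begin{enumerate}
\item[(i)] $|P_2|+\dots+|P_{n-1}|\lesssim1/Q_m$ at the end of round $m$.
\item[(ii)] When $k$ is twisted in round $m$, one of $P_k,P_{k+1}$ has area
$\lesssim Q_m^{-R}$ both just before and just after the twist.
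\end{enumerate}
Then for $m_0$ large there is a staircase of area one that admits all the
twists, has minimal nonergodic $\cF_v$, and satisfies
\begin{equation}\label{eq:ends}
  x_0(m)y_0(m)\gtrsim1,\qquad x_n(m)y_n(m)\gtrsim1.
\end{equation}
If for some $D>0$ this staircase also satisfies
\begin{enumerate}
\item[(iii)] $x_i(m)y_i(m)\gtrsim Q_m^{-D}$ for all $i$ and $m$,
\end{enumerate}
then $d(t)\le\frac DR(\log t+\theta\log\log t)+C$ for all large $t$.
\end{proposition}
\begin{proof}
In a truncated solution, $|P_1|+\dots+|P_k|$ changes only when $k$ is
twisted, and its final value is $1/2$. Since $\sum Q_m^{-R}<\infty$, (ii)
keeps it in $[\frac14,\frac34]$ if $m_0$ is large. The widths at a given
stage are bounded independently of $M$. Letting $M\to\infty$ along a
subsequence, we obtain nonnegative widths at all stages that satisfy
\eqref{eq:twist} and all the bounds above. Some width is positive at every
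stage, and going backward in \eqref{eq:twist} positivity spreads to every
letter. So all widths are positive, and we have a staircase admitting all
the twists. Its vertical foliation is minimal by Lemma~\ref{lem:product}.

Let $A_m$ be the set $P_1\cup\dots\cup P_k$ at the end of round $m$. A
twist of $k$ repartitions $P_k\cup P_{k+1}$, so (ii) gives
$|A_m\triangle A_{m-1}|\lesssim Q_m^{-R}$. Hence $A_m$ converges in measure
to a set $A$ with area in $[\frac14,\frac34]$. The boundary of $A_m$
consists of two sides of width $x_k(m)$. The vertical flow for time $u$
therefore changes $A_m$ by a set of area at most $2|u|\,x_k(m)$, which
tends to $0$. So $A$ is invariant, and $\cF_v$ is not ergodic.

By (i), $|P_1|\ge1/8$ at the end of each round. At that stage
$y_0\asymp y_1$. Also $x_0\ge x_1$, because the next twist of $0$ comes
before that of $1$. Thus $x_0y_0\gtrsim|P_1|\gtrsim1$. The same argument
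applies at the other end, proving \eqref{eq:ends}.

Finally, let $t$ be large and let $\gamma$ be a saddle connection with
$|\gamma|_t\le1$. Then $h(\gamma)\le e^{-t/2}$, so the second alternative
of Lemma~\ref{lem:product} holds, for a twist in some round $m$. By (iii),
$$|\gamma|_t^2\ge2h(\gamma)v(\gamma)\gtrsim Q_m^{-D}.$$
If $B$ is the period of the timetable, then
$Y_{m-B}\le v(\gamma)\le e^{t/2}$. Hence $m\log m\lesssim t$ and
$Q_m^R\lesssim t(\log t)^\theta$. The bound on $d(t)$ follows.
\end{proof}

To verify (iii) we shall use the following consequence of \eqref{eq:twist}
and the fact that widths never increase. If $j$ is a neighbor of $i$, and
$m'$ is the first round after $m$ in which $i$ is twisted, then
\begin{equation}\label{eq:lower}
  x_i(m)\ge x_j(m').
\end{equation}

\section{Nonergodic Examples}\label{S:Examples}

\begin{proof}[Proof of Theorem~\ref{thm:two}]
Since $\theta$ is arbitrary, it suffices to satisfy
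Proposition~\ref{prop:timetable} with $D/R=\eps_*$. In both timetables
below, every occurrence of a letter $0<i<n$ is preceded by a neighbor. By
Lemma~\ref{lem:upper}, at every stage
\begin{equation}\label{eq:next}
  x_i\lesssim1/Y_{m'},\quad\text{where the next twist of $i$ is in round }m'.
\end{equation}
In particular $x_i(m)\lesssim1/Y_{m+1}$ for $0<i<n$, which gives (i).

\emph{The stratum $\cH(2)$.} Take $n=3$, $k=1$, $R=1$, $D=2$ and
$$W_m=(0,1)\ \text{ for $m$ even},\qquad W_m=(3,2)\ \text{ for $m$ odd}.$$
Just before and just after the twist of $1$ in an even round $m$,
$$x_1\lesssim1/Y_m,\quad y_2\lesssim Y_{m-1},\quad
  x_2\lesssim1/Y_{m+1},\quad y_1\lesssim Y_m.$$
So $|P_2|\lesssim1/Q_m$, which is (ii). Between its twists in rounds $m$
and $m+2$, the letter $1$ has $y_1\gtrsim Y_m$. By \eqref{eq:lower} and
\eqref{eq:ends} it has $x_1\ge x_0(m+2)\gtrsim1/Y_{m+2}$. The letter $2$ is
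symmetric. Together with \eqref{eq:ends}, this gives (iii).

\emph{The stratum $\cH(1,1)$.} Take $n=4$, $k=2$, $R=2$, $D=3$ and
$$W_m=(0,1),\quad(4,3,2),\quad(4,3),\quad(0,1,2)$$
for $m\equiv0,1,2,3\pmod4$ respectively. This timetable is invariant under
$(i,m)\mapsto(4-i,m+2)$. For the letter $2$ it is therefore enough to
consider a round $m\equiv1$. Just after its twist in that round,
\eqref{eq:next} gives
$$x_1\lesssim1/Y_{m+2},\qquad x_2\lesssim1/Y_{m+2},\qquad
  x_3\lesssim1/Y_{m+1}.$$
The twist has bounded order, so $x_2\lesssim1/Y_{m+1}$ just before it. At
both stages $y_1\lesssim Y_{m-1}$ and $y_2\lesssim Y_m$. Hence
$|P_2|=x_1y_2+x_2y_1\lesssim Q_m^{-2}$, which is (ii).

By \eqref{eq:lower} and \eqref{eq:ends}, the bound \eqref{eq:next} can be
reversed for $i=1,3$. Successive twists of either of these letters are at
most three rounds apart, so (iii) holds for them. Between its twists in
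rounds $m-2$ and $m\equiv1$, the letter $2$ has $y_2\gtrsim Y_{m-2}$ and
$x_2\ge x_3(m)\gtrsim1/Y_{m+1}$. So (iii) holds for it as well.
\end{proof}

In higher genus we protect the middle of the staircase by a series of
gates, each of which opens twice as often as the one outside it.

\begin{proof}[Proof of Theorem~\ref{thm:high}]
The lower bound follows from Theorem~\ref{thm:main}, since $\nu\le4g-3$.

For the upper bound take $n=2g$ and $k=g$, and write $i^*=n-i$. Note that
$4L+1\le g\le4L+4$. For $1\le j\le L$ put
$$a_j=4j-2,\qquad b_j=4j-1,\qquad T_j=2^{L+1-j}.$$
The \emph{$j$th gate} consists of the letters $a_j,b_j,a_j^*,b_j^*$. Let
$W_m$ be obtained from the word
$$(0,\,0^*,\,1,\,1^*,\,\dots,\,g-1,\,(g-1)^*,\,g)$$
by deleting the $j$th gate for each $j$ such that $T_j$ does not divide
$m$. We shall verify the hypotheses of Proposition~\ref{prop:timetable}
with
$$R=2^{L+1}+L-2,\qquad D=2^{L+1}+3L+2.$$
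This gives $\eps_g\le D/R$, and $D/R\le1+(L+2)2^{-L}$ because $L\ge2$.

\emph{Step 1: conditions} (i) \emph{and} (ii). Consider a truncated
solution. Let $I_0(m)=1$, and for $j\ge1$ let $I_j(m)$ be the sum of
$|P_i|$ over $b_j<i\le b_j^*$ at the end of round $m$. We show by induction
on $j$ that
\begin{equation}\label{eq:inner}
  I_j(m)\lesssim Q_m^{-R_j},\qquad R_j=\sum_{l=1}^j(T_l+1).
\end{equation}

Let $j\ge1$ and write $a,b,T$ for $a_j,b_j,T_j$. The quantity $I_j$ changes
only in rounds divisible by $T$. Let $m\le M$ be such a round. All letters
from $a-1$ to $(a-1)^*$ occur in $W_m$, so they have height $\asymp Y_m$ at
the end of the round. Therefore
\begin{align*}
  x_i(m)&\lesssim I_{j-1}(m)/Y_m&&\text{for }a-1\le i\le(a-1)^*,\\
  x_i(m)&\lesssim I_j(m)/Y_m&&\text{for }b\le i\le b^*.
\end{align*}
By Lemma~\ref{lem:upper}, the twists of $a,\dots,a^*$ in this round have
bounded order. Undoing them from the middle outward, we get
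\begin{align}
  x_a(m-1)+x_{a^*}(m-1)&\lesssim I_{j-1}(m)/Y_m,\label{eq:outer}\\
  \max_{b\le i\le b^*}x_i(m-1)&\lesssim
     I_j(m)/Y_m+x_a(m)+x_{a^*}(m).\label{eq:inside}
\end{align}
If $m+T>M$, then $I_j(m)=x_a(m)=x_{a^*}(m)=0$, and so $I_j(m-1)=0$.
Otherwise these three quantities keep their values until the end of round
$m+T-1$. Apply \eqref{eq:outer} to round $m+T$ and substitute in
\eqref{eq:inside}. Since all heights are $\lesssim Y_{m-1}$ at the end of
round $m-1$, we obtain
$$I_j(m-1)\lesssim Q_m^{-1}I_j(m+T-1)+Q_m^{-T-1}I_{j-1}(m+T).$$
By the inductive hypothesis, the numbers $z_m=Q_m^{R_j}I_j(m-1)$ satisfy
$z_m\le C(z_{m+T}/Q_m+1)$. If $Q_{m_0}\ge2C$, downward induction on the
multiples $m$ of $T$ gives $z_m\le2C$. This proves \eqref{eq:inner}.

The twist of $g$ ends each round and preserves $|P_g|+|P_{g+1}|$, which is
at most $I_L(m)$. As $R_L=R$, (ii) follows. Lemma~\ref{lem:upper} gives
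$x_i(m)\lesssim1/Y_{m+1}$ for $i=1,2,3$ and their mirror images. So
$P_2,P_3,P_{n-2},P_{n-1}$ have area $\lesssim1/Q_m$ at the end of round
$m$. With \eqref{eq:inner} for $j=1$, this gives (i).

\emph{Step 2: condition} (iii). Consider the staircase provided by
Proposition~\ref{prop:timetable}. We treat the letters $i\le g$; the
argument for the others is the same. Say that a letter occurring in every
word has \emph{cost} $S$ if $x_i(m)\gtrsim1/Y_{m+S}$ for all $m$. In that
case $x_i(m)y_i(m)\gtrsim Q_m^{-S}$. By \eqref{eq:lower}, if $i$ has cost
$S$ and $i+1$ occurs in every word, then $i+1$ has cost $S+1$. We claim
that the letter $4j$ has cost
$$S_j=\sum_{l=1}^j(T_l+3)=2^{L+1}-2^{L+1-j}+3j\qquad(0\le j\le L).$$

For $j=0$ this is \eqref{eq:ends}. Assume it for $j-1$, and write $a,b,T$
as before and $S=S_{j-1}$. The letter $a-1$ has cost $S+1$. Given $m$, let
$m'$ be the least multiple of $T$ greater than $m$. Two applications of
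\eqref{eq:lower} give
\begin{equation}\label{eq:gate}
  x_a(m)\gtrsim1/Y_{m'+S+1},\qquad
  x_b(m)\ge x_a(m')\gtrsim1/Y_{m'+T+S+1}.
\end{equation}
Let $p=4j=b+1$. In a round $l$ not divisible by $T$, neither neighbor of
$p$ is twisted before $p$. By \eqref{eq:heights}, the twist of $p$ then has
order $\gtrsim Q_l$, so that
$$x_p(l-1)\gtrsim Q_l\bigl(x_b(l)+x_{p+1}(l-1)\bigr)
  \ge Q_l\bigl(x_b(l)+x_p(l)\bigr).$$
If $m\le m'-2$, we use this for $l=m'-1,\dots,m+1$ and find
$$x_p(m)\gtrsim\frac{Y_{m'-1}}{Y_m}\,x_b(m'-1)\gtrsim\frac1{Y_{m+T+S+2}}.$$
If $m=m'-1$, the case just treated applies to $m+1$, since $T\ge2$. Then
$x_p(m)\ge x_p(m+1)\gtrsim1/Y_{m+T+S+3}$. This proves the claim.

Every letter $i\le g$ outside the gates now has cost $S_L+4=D$. The letters
$a_j$ and $b_j$ have height $\gtrsim Y_{m'-T_j}$ at the end of round $m$.
By \eqref{eq:gate} they satisfy (iii) with the exponent
$$S_{j-1}+2T_j+1=2^{L+1}+3j-2\le D.$$
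Thus (iii) holds for all letters.
\end{proof}

\begin{thebibliography}{KMS}
\bibitem[CT]{CT} J.~Chaika and R.~Trevi\~no, \emph{Logarithmic laws and
unique ergodicity}, J. Mod. Dyn. \textbf{11} (2017); arXiv:1603.00076.

\bibitem[CE]{CE} Y.~Cheung and A.~Eskin, \emph{Unique ergodicity of
translation flows}, Fields Inst. Commun. \textbf{51} (2007);
arXiv:math/0608004.

\bibitem[CE2]{CE2} Y.~Cheung and A.~Eskin, \emph{Slow divergence and unique
ergodicity}, arXiv:0711.0240.

\bibitem[CM]{CM} Y.~Cheung and H.~Masur, \emph{Minimal non-ergodic
directions on genus-2 translation surfaces}, Ergodic Theory Dynam. Systems
\textbf{26} (2006).

\bibitem[DU]{DU} V.~Delecroix and C.~Ulcigrai, \emph{Diagonal changes for
surfaces in hyperelliptic components}, Geom. Dedicata \textbf{176} (2015).

\bibitem[Fo]{Fo} G.~Forni, \emph{Deviation of ergodic averages for
area-preserving flows on surfaces of higher genus}, Ann. of Math.
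\textbf{155} (2002).

\bibitem[KMS]{KMS} S.~Kerckhoff, H.~Masur and J.~Smillie, \emph{Ergodicity
of billiard flows and quadratic differentials}, Ann. of Math. \textbf{124}
(1986).

\bibitem[Ma]{Ma} H.~Masur, \emph{Hausdorff dimension of the set of
nonergodic foliations of a quadratic differential}, Duke Math. J.
\textbf{66} (1992).

\bibitem[MS]{MS} H.~Masur and J.~Smillie, \emph{Hausdorff dimension of sets
of nonergodic measured foliations}, Ann. of Math. \textbf{134} (1991).

\bibitem[MT]{MT} H.~Masur and S.~Tabachnikov, \emph{Rational billiards and
flat structures}, Handbook of Dynamical Systems, Vol.~1A, North-Holland,
2002.

\bibitem[Tr]{Tr} R.~Trevi\~no, \emph{On the ergodicity of flat surfaces of
finite area}, Geom. Funct. Anal. \textbf{24} (2014); arXiv:1211.1313.
\end{thebibliography}

\end{document}
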